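# Static axially symmetric Einstein-Yang-Mills-dilaton black holes: existence of neutral and charged sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Einstein-Yang-Mills and Einstein-Yang-Mills-dilaton theory possess static, asymptotically flat black holes which are axially but not spherically symmetric. The solutions carry two winding numbers $n\pm m$, one for each half of the symmetry axis. For every dilaton coupling, every non-extremal abelian black hole of magnetic charge $n>1$ is the limit of an infinite sequence of them, all with the same horizon area and with magnetic charge $m<n$. For $m=0$ the solutions belong to the class studied numerically by Kleihaus and Kunz. For $m>0$ they form a new class of magnetically charged black holes with non-abelian hair.

## I. INTRODUCTION

A static black hole of Einstein-Maxwell theory is determined by its mass and charges, and it is spherically symmetric [1]. Non-abelian gauge fields evade the first statement. SU(2) Einstein-Yang-Mills (EYM) theory has static spherical black holes with hair, found numerically in [2] and proved to exist in [3]. They are magnetically neutral. Indeed, by the "non-abelian baldness" theorem [4], a static spherical SU(2) black hole with magnetic charge is an embedded Reissner-Nordström (RN) solution.

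Kleihaus and Kunz [5] gave numerical evidence against the second statement. They computed neutral axially symmetric black holes with winding number $n>1$ in EYM and Einstein-Yang-Mills-dilaton (EYMD) theory, and observed sequences approaching the abelian black hole of charge $n$. Further neutral branches were computed in [6]. Perturbative non-spherical black holes are known in theories with massive vector fields [7]. To our knowledge no existence proof for the solutions of [5] has been published; see also the review [8].

Here we prove existence and convergence of such sequences for all winding numbers, all dilaton couplings and all non-extremal limiting black holes. We also enlarge the class by allowing different winding numbers on the two half-axes. The hair then screens only part of the charge, so the baldness theorem fails without spherical symmetry.

The proof rests on the instability of non-abelian monopoles [9]. A min-max origin of EYM solutions was proposed heuristically in [10]. Our min-max scheme is a local version of Clark's theorem, in the spirit of [11], and the elimination of the metric is modelled on Brill's mass integral [12].

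Section II contains the ansatz and the boundary conditions, and section III the abelian solutions and their negative modes. The theorem is stated and proved in section IV. Section V gives the conclusions. Elliptic estimates are collected in Appendix A, and the analysis at infinity in Appendix B.

## II. STATIC AXIALLY SYMMETRIC ANSATZ

### A. Ansatz and field equations

In the dimensionless units of [5] the Lagrangian is $\mathcal R-2(\partial\Phi)^2-e^{2\gamma\Phi}F^a_{\mu\nu}F^{a\mu\nu}$, with $\gamma\ge0$. On $\Omega=\{s>0,\ 0<\theta<\pi\}$ we take

$$g=-N^2dt^2+e^{2\lambda}(c^2ds^2+d\theta^2)+X^2d\phi^2,\tag{1}$$

$$A=-a\,T_3+(\psi_1T_1+\psi_2T_2)\,d\phi ,\qquad [T_a,T_b]=\epsilon_{abc}T_c .\tag{2}$$

Here $a$ is a one-form on $\Omega$ and $c=c(s)>0$. The function $c$ can be absorbed into $\tilde s=\int_0^sc\,ds$, and $e^{\tilde s}$ is proportional to the isotropic radius. The symbols $\nabla,\Delta$ refer to the flat metric $d\tilde s^2+d\theta^2$, and $\zeta=\tilde s+i\theta$. We set

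$$\psi=\psi_1+i\psi_2,\quad D=d-ia,\quad f=\partial_sa_\theta-\partial_\theta a_s,\quad W=NX,\quad \Lambda=\log(Ne^\lambda),$$

$$P=e^{2\gamma\Phi}|D\psi|^2/X^2,\qquad Z=e^{2\gamma\Phi-2\lambda}f^2/c^2 .$$

The ansatz of [5] is $\psi=n\sin\theta\,(H_3+\cot\theta+iH_4)$, $a=H_2d\theta-H_1d\tilde s$.

The Einstein and dilaton equations are

$$\begin{gathered}\Delta W=2WZ,\qquad \nabla\!\cdot(W\nabla\log N)=W(P+Z),\qquad \nabla\!\cdot(W\nabla\Phi)=\gamma W(P+Z),\\ \Delta\Lambda+|\nabla\log N|^2+|\nabla\Phi|^2+Z-P=0,\end{gathered}\tag{3}$$

together with the constraint

$$Q:=W_{\zeta\zeta}-2\Lambda_\zeta W_\zeta+2W\big[(\log N)_\zeta^2+\Phi_\zeta^2+P_{\zeta\zeta}\big]=0 .\tag{4}$$

Here $P_{\zeta\zeta}=e^{2\gamma\Phi}X^{-2}\sum_a(D_\zeta\psi)_a^2$.

Let $w=We^{2\gamma\Phi}/X^2$, $w'=We^{2\gamma\Phi-2\lambda}$, $\chi=w'f$ and $j=\mathrm{Im}(\bar\psi D\psi)$. For $c=1$ the Yang-Mills equations read

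$$D\cdot(wD\psi)=0,\qquad \partial_s\chi=-wj_\theta,\qquad\partial_\theta\chi=wj_s .\tag{5}$$

### B. Boundary conditions

On the axis we require $X=0$ and $e^\lambda=|\partial_\theta X|$. At the horizon $s=0$ we require $N=0$, with constant surface gravity $\kappa=e^{-\lambda}\partial_{\tilde s}N$. At infinity $N\to1$, $\Phi\to0$, and the metric becomes flat.

We fix integers $n_+\ge n_-\ge1$ with $n_+\geq2$, and write

$$n=\tfrac12(n_++n_-),\qquad m=\tfrac12(n_+-n_-).$$

The gauge field satisfies $\psi=n_+$ at $\theta=0$ and $\psi=-n_-$ at $\theta=\pi$, up to gauge. The transformations $\exp(\pm n_\pm\phi T_1)$ lead to regular gauges near the two half-axes. They define an SU(2) bundle if $n$ is an integer, and an SO(3) bundle otherwise.

Regularity is expressed on the Euclidean section $M=\mathbb R^2\times S^2$, where $\tau=it$ is an angle. On $M$, (2) is the general connection invariant under rotations and reflections of $\tau$ and $\phi$. The reflection of $\phi$ is accompanied by a gauge rotation by $\pi$ about $T_3$. Smooth invariant fields on $M$ are smooth in $s^2$, so they continue to Lorentzian fields with a regular bifurcate horizon.

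### C. Mass, temperature and entropy

The mass $\mu$ and the dilaton charge $\Sigma$ are the limits at infinity of $\frac12\int W\partial_{\tilde s}\log N\,d\theta$ and $\frac12\int W\partial_{\tilde s}\Phi\,d\theta$. Let $\mathcal A$ be the horizon area, $T=\kappa/2\pi$ and $S=\mathcal A/4$. Integration of (3) gives the relations of [5],

$$\mu=2TS+\tfrac12\int W(P+Z)\,d\tilde s\,d\theta,\qquad \Sigma=\gamma(\mu-2TS).\tag{6}$$

## III. SPHERICALLY SYMMETRIC SOLUTIONS

### A. Abelian black holes

For $b>0$ define $r_\pm$ by $r_+-r_-=2b$ and $r_+r_-=(1+\gamma^2)n^2$. Put

$$r=\tfrac12(r_++r_-)+b\cosh s,\qquad R=r(1-r_-/r)^{\gamma^2/(1+\gamma^2)} .$$

The abelian black hole of charge $n$ [13] has $c=1$, $a=0$ and

$$\begin{gathered}N_0=\frac{b\sinh s}{R},\qquad e^{\lambda_0}=R,\qquad X_0=R\sin\theta,\\ \Phi_0=\frac{\gamma}{1+\gamma^2}\log\Big(1-\frac{r_-}r\Big),\qquad \psi_0=n\cos\theta+m .\end{gathered}\tag{7}$$

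Thus $W_0=b\sinh s\sin\theta$, and $P$ equals $p_0:=n^2/r^2$. The isotropic horizon radius is $b/2$. The area

$$\mathcal A(b)=4\pi r_+^{2/(1+\gamma^2)}(2b)^{2\gamma^2/(1+\gamma^2)}$$

satisfies $\mathcal A'(b)>0$. It takes all positive values if $\gamma>0$, and all values above $4\pi n^2$ if $\gamma=0$.

We denote the connection (7) by $A_0$. Norms on $M$ refer to the Euclidean metric of (7), which has bounded geometry. Integrals over $\Omega$ use $ds\,d\theta$, and $\langle\cdot\rangle=\frac12\int_0^\pi(\cdot)\sin\theta\,d\theta$.

A gauge field enters (3) only through the densities $\mathbf p=(p_1,p_2,p_3)$,

$$p_1=\frac{|D_s\psi|^2}{r^2\sin^2\theta},\qquad p_2=\frac{|D_\theta\psi|^2}{r^2\sin^2\theta},\qquad p_3=\frac{f^2}{r^2}.$$

Their sum is $R^2e^{2\gamma\Phi_0}|F|^2$. For $A_0$ we have $\mathbf p_0=(0,p_0,0)$. We put $d(\mathbf p)=\int W_0|\mathbf p-\mathbf p_0|$, where $|\cdot|$ is the sum over components.

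### B. Negative modes

The function $u=\sin^{n_+}\!\frac\theta2\,\cos^{n_-}\!\frac\theta2$ satisfies $u'=u\psi_0/\sin\theta$. For real $G\in C_c^\infty(0,\infty)$ consider

$$\psi=\psi_0+iG(s)u,\qquad a=G(s)\frac{u}{\sin\theta}\,d\theta .\tag{8}$$

This is smooth on $M$. In the regular gauge near $\theta=0$ the perturbation is a smooth multiple of $d(e^{i\phi}\tan\frac\theta2)^{n_+}$, and similarly near $\theta=\pi$.

We find $D_s\psi=iG'u$, $f=G'u/\sin\theta$ and $D_\theta\psi=-n\sin\theta+G^2u^2/\sin\theta$. With $\varpi=b\sinh s/r^2$ this gives

$$\int W_0(p_1+p_2+p_3-p_0)=2\int_0^\pi\frac{u^2d\theta}{\sin\theta}\int\varpi\,(G'^2-nG^2)\,ds+O(G^4).\tag{9}$$

At large $s$ we have $\varpi\sim\mathrm{const}\cdot e^{-s}$. For $G=e^{s/2}\tilde G$ the radial form then tends to a positive multiple of $\int(\tilde G'^2-(n-\frac14)\tilde G^2)$. Disjoint translates of a wide bump show that it is negative on spaces of arbitrarily large dimension.

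## IV. AXIALLY SYMMETRIC SOLUTIONS

**Theorem.** *Fix $\gamma\ge0$, $b>0$ and $n_\pm$ as above. There is an infinite sequence of mutually non-isometric static solutions (1), (2) of the EYMD equations with the following properties.*

1. *They are smooth and asymptotically flat, with a regular non-degenerate horizon of area $\mathcal A(b)$.*
2. *The gauge field is non-abelian. Every Killing field tangent to the static slices and commuting with $\partial_t$ is a multiple of $\partial_\phi$.*
3. *The magnetic charge is $m$. That is, the magnetic field $B$ satisfies $r^2|B|\to m$ uniformly, and its tangential part is $o(r^{-2})$.*
4. *Modulo gauge and coordinate changes, the sequence converges to (7) smoothly on compact sets. The quantities $\mu$, $T$ and $\Sigma$ converge as well.*

*For $m=0$ the solutions can be chosen symmetric under reflection in the equatorial plane.*

### A. Elimination of the metric and the dilaton

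Fix a bump $\omega\ge0$ supported in $(1,2)$ with $\int\omega\,ds=1$. Write

$$c=1+\xi\omega,\quad W=W_0v,\quad N=N_0e^\nu,\quad \Phi=\Phi_0+\eta,\quad \Lambda=\log(b\sinh s)+\alpha ,$$

and $\sigma=\nu+\gamma\eta$. Then

$$P=(p_1/c^2+p_2)\,e^{2\sigma}/v^2,\qquad Z=p_3\,e^{2\sigma-2\alpha}/c^2 .$$

The conditions of section II.B, together with $\mathcal A=\mathcal A(b)$, become

$$\alpha=\log v\ \text{ on the axis},\qquad \alpha=2\nu-\log\langle v\rangle\ \text{ at } s=0 .\tag{10}$$

These boundary values need not match at the two corners of $\Omega$. The constant $\xi$ will be used to remove the mismatch.

Let $\mathcal P$ be the space of $\mathbf p$ with $\mathbf p/R^2\in L^1(M)\cap L^{100}(M)$. The following is proved in Appendix A.

**Proposition 1.** *Let $\mathbf p$ lie in a small ball about $\mathbf p_0$ in $\mathcal P$, and let $\xi$ be small.*

*(a) Equations (3), (10) have a unique small solution, depending smoothly on $(\mathbf p,\xi)$. The functions $v-1,\nu,\eta,\alpha$ vanish at infinity. Up to the boundary, $v,\nu,\eta$ are $C^{1,13/15}$ with zero normal derivative. The function $\alpha$ is $C^1$, apart from a multiple of the polar angle at each corner.*

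*(b) There is a smooth function $I(\mathbf p,\xi)$ with*

$$\delta I=\int W_0\sum_ih_i\,\delta p_i-2\,\delta\xi\int\omega\,\mathrm{Re}\,Q,\tag{11}$$

*where $(h_1,h_2,h_3)=e^{2\sigma}\big(1/(cv),\,c/v,\,ve^{-2\alpha}/c\big)$. If $\xi=0$ and $p_3=0$, then*

$$I=\int W_0\big[|\nabla\nu|^2+|\nabla\eta|^2+(p_1+p_2)e^{2\sigma}-p_0-2p_0\sigma\big].\tag{12}$$

*(c) $I$ has a non-degenerate maximum in $\xi$ at a point $\xi(\mathbf p)$, with $\xi(\mathbf p_0)=0$.*

*(d) If $\mathbf p_l\to\mathbf p$ in $L^1_{\rm loc}$ within a smaller ball, then $\xi(\mathbf p_l)\to\xi(\mathbf p)$, and the $h_i$ converge locally uniformly.*

From now on $\xi=\xi(\mathbf p)$ and $J(\mathbf p)=I(\mathbf p,\xi(\mathbf p))$. Then

$$J(\mathbf p_0)=0,\qquad \delta J=\int W_0\sum_ih_i\,\delta p_i,\qquad \int\omega\,\mathrm{Re}\,Q=0 .\tag{13}$$

The $h_i$ equal $1$ at $\mathbf p_0$, so we may assume $\frac12\le h_i\le2$.

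**Lemma 2.** *Suppose $p_i\ge0$ and $\langle\sqrt{p_2}\rangle\ge\sqrt{p_0}$ for almost every $s$. Then $J(\mathbf p)\ge0$, with equality only for $\mathbf p=\mathbf p_0$.*

*Proof.* Since $h_i>0$, and $J$ is a maximum over $\xi$, we have $J(\mathbf p)\ge J(0,p_2,0)\ge I(0,p_2,0;\,\xi=0)$.

Onofri's inequality [14] on the unit sphere states that $\log\langle e^{-2\sigma}\rangle\le\langle\sigma_\theta^2\rangle-2\langle\sigma\rangle$. Together with Cauchy-Schwarz and $1/x\ge1-\log x$, it gives

$$\langle p_2e^{2\sigma}\rangle\ge\frac{p_0}{\langle e^{-2\sigma}\rangle}\ge p_0\big(1+2\langle\sigma\rangle-\langle\sigma_\theta^2\rangle\big).$$

Moreover $|\nabla\nu|^2+|\nabla\eta|^2\ge|\nabla\sigma|^2/(1+\gamma^2)$. Hence (12) is at least

$$\frac1{1+\gamma^2}\int W_0\Big[\sigma_s^2+\Big(1-\frac{r_+r_-}{r^2}\Big)\sigma_\theta^2\Big]\ge0 .$$

Equality forces $p_1=p_3=0$ and $\sigma=0$, and then $p_2=p_0$. ∎

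### B. Min-max construction

Let $q=400$. We consider invariant connections with $A-A_0\in W^{1,2}\cap W^{1,q}(M)$. If $m=0$ we may impose the equatorial reflection as well. We write $J(A)$ and $d(A)$ for $J(\mathbf p(A))$ and $d(\mathbf p(A))$.

Constants $K$ and $\delta$ will be chosen in this order. We work in

$$\mathcal K=\{A:\ \|F\|_q\le K,\ d(A)\le\delta\}.$$

By interpolation, $\mathbf p(A)$ is as close to $\mathbf p_0$ in $\mathcal P$ as we wish once $\delta$ is small. The same holds with $2K,2\delta$ in place of $K,\delta$.

Put $H_0=e^{2\gamma\Phi_0}$. Let $H$ multiply the three components of $F$ by $H_0h_i$. With a suitable normalization of the volume, (13) gives

$$dJ(A)\,e=\int_M(HF,d_Ae).$$

The equation $d_A^*(HF)=0$ is the Yang-Mills equation for the metric and dilaton of Proposition 1. We define a descent direction $\beta=\beta(A)$ by

$$\int_MH_0\big[(\nabla_A\beta,\nabla_Ae)+(\beta,e)\big]=-\int_M(HF,d_Ae)\quad\text{for all }e.\tag{14}$$

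By uniqueness $\beta$ is invariant. Let $\|\beta\|_A$ be the norm defined by the left side. Then $dJ(A)\beta=-\|\beta\|_A^2$.

Appendix A.C shows that $\beta$ depends smoothly on $A$, and that

$$\|F+d_A\beta\|_q\le\tfrac12\|F\|_q+C_1\tag{15}$$

for small $\delta$, with $C_1$ independent of $K$. We choose $K>2C_1+\|F_{A_0}\|_q$.

Along the flow $\dot A=\beta(A)$ we have $\dot F=-F+(F+d_A\beta)$. So the bound $\|F\|_q\le K$ is preserved. On $\mathcal K$, the norms of $\beta$ in $L^2\cap L^\infty$ and of $\nabla_A\beta$ in $L^2\cap L^q$ are bounded. The flow therefore exists as long as $d\le\delta$, and it satisfies

$$\dot J=-\|\beta\|_A^2,\qquad|\dot d|\le C\|\beta\|_A .\tag{16}$$

A *critical field* is a $W^{1,q}_{\rm loc}$ connection on $M$ with the following properties:

- It has the form (2) over $\Omega$, with $|\psi|\to n_\pm$ on the half-axes.
- It obeys $\|F\|_q\le K$ and $d\le\delta$.
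- It solves $d_A^*(HF)=0$ with $H=H(\mathbf p(A))$.

We do not require $A-A_0\in L^2$.

**Lemma 3.** *Let $A_l\in\mathcal K$, $J(A_l)\le0$ and $\|\beta(A_l)\|_{A_l}\to0$. Then a subsequence converges locally, modulo gauge, to a critical field $A$ with $J(A)\le0$. If $d(A)=0$, then $d(A_l)\to0$ along this subsequence.*

*Proof.* By Uhlenbeck's theorem [15], connections with curvature bounded in $L^q$ subconverge modulo gauge, weakly in $W^{1,q}_{\rm loc}$ and hence locally uniformly.

Over $\Omega$ we can use abelian Coulomb gauges instead, so the limit has the form (2). The bound on $F$ gives $\big||\psi|-n_\pm\big|\le\int|D_\theta\psi|\,d\theta\to0$ at the axis, uniformly in $l$. So the boundary values persist.

By Proposition 1(a) and its proof, the $H_l$ subconverge locally uniformly. Insert $e=\varphi^2(A_l-A)$ in (14), with a cutoff $\varphi$. This gives

$$\int\varphi^2\big(H_l(F_l-F),F_l-F\big)\to0 .$$

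Hence $\mathbf p_l\to\mathbf p(A)$ in $L^1_{\rm loc}$. Proposition 1(d) identifies the limit of $H_l$, and $A$ is a critical field.

The negative parts of the components of $\mathbf p_l-\mathbf p$ are dominated by $\mathbf p$, so they tend to zero in $L^1(W_0)$. By (13),

$$0\ge J(A_l)\ge J(A)+\tfrac12\int W_0|\mathbf p_l-\mathbf p|-o(1).$$

Both remaining claims follow. ∎

**Proposition 4.** *For every small $\delta$ there is a critical field with $J\le0$ and $0<d\le\delta$.*

*Proof.* Suppose there is none. By Lemma 3, $\|\beta\|_A$ has a positive lower bound on $\mathcal K\cap\{J\le0,\ d\ge\delta/2\}$. It also has one on each set $\mathcal K\cap\{J\le-\varepsilon\}$ with $\varepsilon>0$.

By (16) there is then an $\varepsilon_0>0$ such that a flow line with $J<0$ loses more than $\varepsilon_0$ in passing from $d=\delta/2$ to $d=\delta$. So every flow line starting in $\mathcal K\cap\{-\varepsilon_0<J<0,\ d<\delta/2\}$ reaches the level $J=-\varepsilon_0$ inside $\mathcal K$ in finite time. This time depends continuously on the initial point.

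The involution $(\psi,a)\mapsto(\bar\psi,-a)$ is a constant gauge rotation, so it commutes with the flow. On (8) it acts as $G\mapsto-G$. For these fields $\mathbf p-\mathbf p_0=O(G^2)$, so $J$ equals (9) up to $O(G^4)$. For every $l$, a small sphere in an $(l+1)$-dimensional negative space of (9) therefore flows to an equivariant continuous map

$$S^l\to\mathcal K\cap\{J=-\varepsilon_0\}.$$

The meridional holonomy $\vartheta(s)=\int_0^\pi a_\theta\,d\theta$ is continuous in $A$ and odd under the involution. Let $s_1,s_2,\dots$ be dense in $(0,\infty)$. The Borsuk-Ulam theorem provides $A_l\in\mathcal K$ with

$$J(A_l)=-\varepsilon_0,\qquad\vartheta_l(s_1)=\dots=\vartheta_l(s_l)=0 .$$

Invariance forces $a_s=0$ on the axis, so $\vartheta'=\int f\,d\theta$. This is bounded in $L^2_{\rm loc}$ on $\mathcal K$. Hence $\vartheta_l\to0$ locally uniformly.

Parallel transport along a meridian gives

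$$\langle\sqrt{p_2}\rangle=\frac1{2r}\int_0^\pi|D_\theta\psi|\,d\theta\ge\frac{|n_++n_-e^{i\vartheta}|}{2r}\ge\sqrt{p_0}\,\big|\cos\tfrac\vartheta2\big| .$$

Increase $\sqrt{p_2}$ by $\sqrt{p_0}\,(1-|\cos\frac{\vartheta_l}2|)$. This changes $\mathbf p(A_l)$ by $o(1)$ in $\mathcal P$, and Lemma 2 applies to the result. Thus $J(A_l)\ge-o(1)$, a contradiction. ∎

### C. Constraint, horizon and axis

A critical field solves (3), (5) and (10). Appendix B.A shows that, uniformly for all critical fields,

$$|F|=O(r^{-2}),\qquad |h|+r|\partial h|=O(r^{-3/4}).\tag{17}$$

Here $h$ stands for the dilaton and the deviations of the metric functions from their flat values.

It remains to prove (4) and smoothness. From now on we write $s$ for $\tilde s$. In $\Omega$ the fields are smooth by elliptic regularity, and the contracted Bianchi identity reduces to $\partial_{\bar\zeta}Q=0$.

Put $W=\tilde v\sinh s\sin\theta$, $N=e^{\tilde\nu}\sinh s$ and $\Lambda=\tilde\alpha+\log\sinh s$. Then

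$$Q=-\tilde v\cosh s\sin\theta\,(\tilde\alpha-2\tilde\nu)_\zeta+i\tilde v\sinh s\cos\theta\,(\tilde\alpha-\log\tilde v)_\zeta+\sinh s\sin\theta\,Q_1,\tag{18}$$

where

$$Q_1=\tilde v_{\zeta\zeta}+\tfrac12\tilde v-2\tilde\alpha_\zeta\tilde v_\zeta+2\tilde v(\tilde\nu_\zeta^2+\Phi_\zeta^2+P_{\zeta\zeta}) .$$

By Appendix A, $Q_1$ is locally in $L^7$ up to the boundary.

Apply the mean value property on discs whose radius is half the distance to $\partial\Omega$. The last term of (18) then contributes nothing at the boundary. The first two terms are real there by (10), and they are bounded at the corners. By reflection, $Q$ extends to an even entire function of period $2\pi i$.

By (17) and the local second-derivative estimates for $v$, the means of $Q$ are $O(e^{s/4})$. So $Q$ is a real constant. By (13) this constant is zero, which proves (4).

Near the corner $\zeta=0$ we have $\tilde\alpha=\frac{2\epsilon}\pi\arg\zeta+C^1$, where $\epsilon$ is the mismatch in (10). Equation (18) gives $Q(0)=\tilde v(0)\epsilon/\pi$. Hence $\epsilon=0$, and likewise at the other corner.

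The metric functions are therefore $C^1$ and have no conical defects. With $\tau$ of period $2\pi/\kappa$, the Euclidean metric is Lipschitz in Cartesian coordinates on $M$. The field equations hold off a set of codimension two, and hence weakly everywhere. In harmonic coordinates [16] and Coulomb gauge they are elliptic, and bootstrapping gives smoothness.

The coordinates $(s,\theta)$, extended by reflection, are isothermal on the totally geodesic surface fixed by the $\tau$ and $\phi$ reflections. So they are smooth too. All these bounds are uniform in the critical field. By (17) they are also uniform on distant shells $s_0\le s\le s_0+1$, after rescaling. This proves part 1.

### D. Limiting solution

*A critical field with $f\equiv0$ and $J\le0$ has $d=0$.* Indeed, (5) gives $j=0$, and we may take $a=0$. The phase of $\psi$ is constant on an open set. By unique continuation, $\psi$ is real after a constant rotation. Its values on the half-axes are then $n_+$ and $\pm n_-$.

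For the upper sign, test $\nabla\cdot(w\nabla\psi)=0$ with $\psi-(n+m\cos\theta)$. This gives $\int w|\nabla\psi|^2\le m^2\int w\sin^2\theta$. Since $m<n$, this is impossible for small $\delta$.

For the lower sign, $\int|\psi_\theta|\,d\theta\ge2n$ for every $s$. Lemma 2 gives $\mathbf p=\mathbf p_0$, and then $\psi=\psi_0$.

Proposition 4 with $\delta\to0$ thus yields solutions $A_l$ with $f_l\not\equiv0$ and $d(A_l)\to0$. The uniform bounds give smooth local subsequential limits. These have $\mathbf p=\mathbf p_0$, so they equal (7) by the preceding argument. Equation (6) gives convergence of $\mu$ and $\Sigma$. This proves part 4.

### E. Magnetic charge and symmetry

Appendix B.A shows that the charge of a critical field is $n$ or $m$. Appendix B.B shows that it is $m$ for all large $l$. This proves part 3.

Since $\chi$ vanishes at the horizon and $\chi\not\equiv0$, there is a point where $\chi\ne0$ and $\nabla\chi\neq0$. By (5), $D\psi\ne0$ there. The curvature components $fT_3$ and $D\psi$ do not commute, so the gauge field is non-abelian.

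In an orthonormal frame the Einstein equations give

$$R_{\hat t\hat t}-R_{\hat\phi\hat\phi}=2e^{-2\lambda}Z .$$

The Killing fields in part 2 act faithfully on the horizon sphere. They therefore span either $\mathbb R\partial_\phi$ or $so(3)$.

In the second case $e^{-2\lambda}Z$ is constant on the orbits, and each orbit meets the axis $\theta=0$. But $n_+\ge2$, so $f\to0$ on this axis by (B3). Then $f\equiv0$, which is false.

Finally, the geometric invariant $\int WZ$ is positive and tends to zero along the sequence. A subsequence is therefore mutually non-isometric. This completes the proof of the theorem. ∎

## V. CONCLUSIONS

Every non-extremal abelian black hole of charge $n>1$ is an accumulation point of static non-spherical black holes with non-abelian hair. There is one sequence for each admissible $m<n$. No smallness of the gravitational or dilaton coupling is needed.

The case $m=0$ establishes the existence of infinite sequences in the class of [5], and their convergence to the charged abelian solution. The case $m>0$ gives charged hairy black holes. The simplest SU(2) example, $(n_+,n_-)=(3,1)$, has the charge of the unit RN solution.

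Our sequences are taken at fixed horizon area, whereas those of [5] have fixed isotropic radius. The proof does not count nodes, so it does not identify the solutions with the individual branches computed there. It also leaves open the shape of the horizon and the limit of vanishing horizon size.

## APPENDIX A: ELLIPTIC ESTIMATES

### A. Green operators

In this subsection $c=1$. For $k=0,1,2$ let $L_k=W_0^{-k}\nabla\cdot(W_0^k\nabla)$, with zero Dirichlet data if $k=0$. The operators $L_1$ and $L_2$ are the Laplacians of $H^2\times S^2$ and $H^3\times S^3$ on invariant functions. In Weyl coordinates $z+i\rho=b\cosh\zeta$, $L_k$ is $|b\sinh\zeta|^2$ times the Laplacian of $\mathbb R^{k+2}$.

Take $(q_0,q_1,q_2)=(7,30,100)$. Let $Y_k$ be the space of $y$ such that

- $\int W_0|y|<\infty$, and
- $y/R^2$ is uniformly in $L^{q_k}$, with weight $\min(W_0,1)^k$, on unit discs of the metric $R^2(ds^2+d\theta^2)$.

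Let $G_k$ be the Green operator of $L_k$. It has three properties on $Y_k$.

*(i) $G_ky$ is bounded and vanishes at infinity.* With respect to $\rho'd\rho'dz'$, the kernels of $-G_0$ and $-G_2$ are $\Gamma/\rho'$ and $\Gamma/\rho$, where

$$\Gamma=\frac1{4\pi}\log\Big(1+\frac{4\rho\rho'}{(\rho-\rho')^2+(z-z')^2}\Big).$$

Both are bounded by a multiple of the ring-averaged Newton kernel. So $|G_ky|$ is bounded by a multiple of the Newton potential in $\mathbb R^3$ of $|y|/|b\sinh\zeta|^2$. This source is integrable and uniformly locally in $L^2$.

*(ii) The second derivatives of $G_ky$ have the same local integrability as $y$.* This is the Calderón-Zygmund estimate on the lifted spaces, or after odd reflection for $k=0$. Hence $G_2y\in C^{1,47/50}$ and $G_1y\in C^{1,13/15}$, with zero normal derivative, and $G_0y\in C^1$.

*(iii) For $k=1,2$, $\int W_0|\nabla G_ky|^2\le C\|y\|^2$.* Multiply the equation by $W_0G_ky$ and use (i). For $k=2$ the term $\frac12\int_{\rho=0}(G_2y)^2dz$ also appears, with the same sign as the gradient term.

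### B. Proof of Proposition 1

*(a)* Put $v=1+G_2y_2$, $\nu=G_1y_1$, $\eta=G_1y_1'$ and $\alpha=G_0y_0+\Pi$. Here $\Pi$ is the bounded harmonic function with boundary values (10). It has the stated behaviour at the corners. For $\xi=0$, equations (3) read

$$\begin{aligned}y_2&=2Zv,\\ y_1&=P+Z-p_0-\nabla\log v\cdot\nabla(\nu+\log N_0),\\ y_1'&=\gamma(P+Z-p_0)-\nabla\log v\cdot\nabla(\eta+\Phi_0),\\ y_0&=P-Z-p_0-|\nabla\nu|^2-|\nabla\eta|^2-2\nabla\nu\cdot\nabla\log N_0-2\nabla\eta\cdot\nabla\Phi_0 .\end{aligned}$$

The only singular coefficient is $\partial_s\log N_0\sim1/s$. By (ii),

$$v_s/s=O(s^{-3/50})\in L^{30}(s\,ds),\qquad \nu_s/s=O(s^{-2/15})\in L^7(ds).$$

Integrability at infinity follows from (iii). So the right sides define a smooth map into $Y_2\times Y_1^2\times Y_0$.

For $\xi\ne0$ there are additional terms of order $\xi$, supported in $1<s<2$. Each equation acquires second derivatives only of its own unknown, and these are controlled by (ii). On this band $\Pi\in W^{2,7}$, because $\log v$ is.

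At $(\mathbf p_0,0)$ the linearization in the $y$'s is triangular. Its only non-trivial diagonal entry is $1-2(1+\gamma^2)p_0G_1$, acting on $y_1+\gamma y_1'$. This is a compact perturbation of the identity, and it is injective by the maximum principle. The implicit function theorem gives (a).

*(b)* Let $\ell(v)=v\log v-v+1$, and let $\partial_n$ be the inward normal derivative. With $c=1$ define

$$\begin{aligned}I_0={}&\int\Big\{W\big[|\nabla\nu|^2+|\nabla\eta|^2+P+Z+p_0(1-2\sigma)\big]-2W_0p_0+\alpha\Delta W\\&\qquad-2W_0\nabla v\cdot(\nu\nabla\log N_0+\eta\nabla\Phi_0)\Big\}+\int_{\rm axis}\ell(v)\,|dz|-2b\,\ell(\langle v\rangle).\end{aligned}$$

All terms converge by (i)–(iii). Variation of $\alpha$, $\nu$ and $\eta$ gives the first three equations (3).

For the variation of $v$ we use

$$\int\alpha\,\Delta\delta W=\int\delta W\Delta\alpha-\int_{\partial\Omega}\alpha\,\partial_n\delta W .$$

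This is Fubini's theorem for the Green and Poisson kernels. The bulk term then gives the last equation (3). The boundary terms are

$$\int_{\rm axis}(\log v-\alpha)\,\delta v\,|dz|+2b\big\langle(2\nu-\alpha-\log\langle v\rangle)\,\delta v\big\rangle ,$$

and they vanish by (10).

For general $c$ let

$$\mathcal L_c=c\big[-\nabla W\cdot\nabla\Lambda+W(|\nabla\log N|^2+|\nabla\Phi|^2+P+Z)\big],$$

with gradients, $P$ and $Z$ as in section II. Put

$$I=I_0+\int(\mathcal L_c-\mathcal L_1)+\int_{\rm axis}(c-1)\,\partial_nW\,(\log\partial_nW-\Lambda-1)\,ds .$$

The added terms are supported in the band. They replace the equations for $c=1$ by those for $c$, and leave (10) unchanged. So the solution of (a) is a stationary point of $I$, and $I(\mathbf p,\xi)$ denotes its value.

Only the explicit dependence on $\mathbf p$ and $\xi$ contributes to $\delta I$. The dependence on $\mathbf p$ gives the $h_i$. For $\xi$, note that $\Delta W=2WZ$ implies

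$$-\partial_c\mathcal L_c=2\,\mathrm{Re}\,Q+W_{\theta\theta}.$$

The $\theta$-integral of $W_{\theta\theta}$ cancels against the axis term. This proves (11). If $\xi=0$ and $p_3=0$, then $v=1$, which gives (12).

*(c)* For $\mathbf p=\mathbf p_0$ the solution is explicit. It is (7) with parameter $b'=be^{-\xi}$ in the coordinate $\tilde s$, with $\Lambda$ increased by the harmonic function

$$\frac{2\epsilon}\pi\,\mathrm{Im}\log\tanh\frac\zeta2 .$$

This function vanishes on the axis and equals $\epsilon$ on the horizon. The area condition gives $\epsilon=\log(\mathcal A(b)/\mathcal A(b'))$.

From (4) we obtain $Q=\epsilon b'/\pi$, and so $\partial_\xi I=-2b'\epsilon$. At $\xi=0$ this vanishes, and

$$\partial_\xi^2I=-2b^2\mathcal A'(b)/\mathcal A(b)<0 .$$

The implicit function theorem gives (c).

*(d)* The sources $y$ belonging to $\mathbf p_l$ are small and bounded, so they subconverge weakly on compact sets. By (i), their parts outside a large sphere contribute uniformly little on compact sets. By (ii), the fields converge locally uniformly, and in $C^1$ away from the corners.

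The limit is a small solution for $\mathbf p$. The condition $\partial_\xi I=0$ involves only $\mathbf p$ and first derivatives on the band, so it passes to the limit. Uniqueness gives (d). ∎

### C. Proof of (15)

For small $\delta$, the norm $\|F\|_2+\|F\|_8$ is bounded independently of $K$. The constants below depend only on this bound.

Cover $M$, with bounded overlap, by balls $U$ of a fixed small radius. On each, Uhlenbeck's theorem [15] gives a gauge with $d^*A=0$ and $\|A\|_{W^{1,8}(U)}\le C\|F\|_{L^8(U)}$. In particular $A$ is bounded.

Equation (14) and the $L^8$ elliptic estimate give, on a smaller ball,

$$\|\beta\|_{W^{1,8}}\le Ce_U,\qquad e_U=\|\beta\|_{W^{1,2}(U)}+\|F\|_{L^8(U)} .$$

Since $d^*A=0$, the Weitzenböck formula turns (14) into

$$\nabla^*\big(H_0\nabla(\beta+A)\big)=-d^*\big((H-H_0)F\big)+\nabla^*R_1+R_2,$$

with $\|R_1\|_\infty+\|R_2\|_8\le Ce_U$. Moreover $F+d_A\beta=d(\beta+A)+O(e_U)$. The $L^q$ estimate gives, on a still smaller ball,

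$$\|F+d_A\beta\|_{L^q}\le C\|H-H_0\|_\infty\|F\|_{L^q(U)}+Ce_U .$$

We may assume that these smaller balls cover $M$. Sum the $q$-th powers, using $\|\beta\|_A\le C\|F\|_2$. For small $\delta$ we obtain (15).

The same local estimates show that the left side of (14) defines an isomorphism

$$W^{1,2}\cap W^{1,q}\to W^{-1,2}\cap W^{-1,q}.$$

It depends smoothly on $A$, and hence so does $\beta$.

## APPENDIX B: BEHAVIOUR AT INFINITY

### A. Decay

For $r\ge r_0$ regard $(\rho,z,\phi)$ as cylindrical coordinates on $\mathbb R^3$. Put

$$h=\big(\log v,\ \log N,\ \Phi,\ \Lambda-\log|b\sinh\zeta|\big).$$

The gauge field energy density is a quadratic form $\mathsf H(B,B)$, with $\mathsf H=1+O(h)$. Its two eigenvalues agree on the axis by (10), so $\mathsf H$ is Lipschitz.

Let $E(\varrho)$ be the energy outside $|x|=\varrho$, and $E(U)$ the energy in a set $U$. For large $r_0$ and small $\delta$, the quantities $|h|$, $|\partial h|$ and $E(r_0)$ are bounded by a small number $\varepsilon$. We need two estimates on balls $U_\ell$ of radius $\ell$.

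*First estimate.* If $\ell\sup_{U_\ell}|F|\le1$, then

$$\ell\sup_{U_{\ell/2}}|\partial h|\le C\sup_{U_\ell}\big(|h|+\ell^2|F|^2\big).\tag{B1}$$

This follows by applying local elliptic estimates to the four equations (3) in turn.

*Second estimate.* If $\ell|\partial h|\le1$ on $U_{3\ell}$, then

$$\sup_{U_{\ell/2}}|F|\le C\big(\ell^{-2}+E(U_\ell)/\ell\big).\tag{B2}$$

To prove this, consider

$$T_{ij}=\tfrac12\mathsf H(B,B)\delta_{ij}-(\mathsf HB)_i\cdot B_j .$$

It has trace $\frac12\mathsf H(B,B)$ and satisfies $\partial_jT_{ij}=-\frac12(\partial_i\mathsf H)(B,B)$. Normalize $\mathsf H(y)=1$ by a linear change of coordinates, and contract with $x-y$. As in [17], the energy in the ball of radius $\varrho$ about $y$, divided by $\varrho$, is non-decreasing up to a factor $e^{C\varrho/\ell}$.

Now choose $y$ to maximize $\mathrm{dist}(y,\partial U_{3\ell/4})^2|F(y)|$. If the maximum is at most $4$, then (B2) holds. Otherwise $|F|\le4|F(y)|$ on the ball of radius $\varrho=|F(y)|^{-1/2}$ about $y$. Hölder estimates in Coulomb gauge show that this ball contains energy at least $\varrho|F(y)|/C$. Monotonicity gives $|F(y)|\le CE(U_\ell)/\ell$, and (B2) follows.

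*Gradient bound.* On a large annulus with inner radius $r_0$, maximize $|\partial h|$ times the distance to the boundary. Suppose the maximum exceeds $20$, and put $\ell=1/(4|\partial h(x)|)\ge1/(4\varepsilon)$ at the maximum point $x$. Then (B2) applies about $x$ and gives $\ell|F|\le C\varepsilon$. Now (B1) gives $\frac14\le C\varepsilon$, which is false.

So $r|\partial h|$ is bounded. Using (B2) and (B1) with $\ell\sim r$, we obtain

$$|F|\le C\big(r^{-2}+E(r/2)/r\big),\qquad r|\partial h|\le C\varepsilon .$$

*Decay of the energy.* Contract $T_{ij}$ with $x$ and integrate over $|x|>\varrho$. The term at infinity vanishes along a sequence of radii, since the energy is finite. With $\varepsilon(\varrho)=\sup_{|x|\ge\varrho/2}(|h|+r|\partial h|)$ we get

$$(\varrho E)'=-2\varrho\int_{|x|=\varrho}|B_{\rm tan}|^2+O(\varepsilon(\varrho))\,(E-\varrho E').$$

First this yields $E\le C\varrho^{-1+C\varepsilon}$, and so $|F|\le Cr^{-2+C\varepsilon}$. Next we apply the Newton potential bound (i) and (B1) successively to $v$, to $(\nu,\eta)$ and to $\alpha$. The sources are $O(r^{-11/4})$, so $|h|+r|\partial h|=O(r^{-3/4})$.

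The error term above is now $O(\varrho^{-3/2})$. Hence $\mathcal E(\varrho)=\varrho E(\varrho)$ is bounded and converges, and $\int\varrho\int|B_{\rm tan}|^2d\varrho<\infty$. This proves (17).

*The possible charges.* Rescale the field along any sequence of radii tending to infinity. A subsequence converges to a flat-space solution with $B_{\rm tan}=0$, that is, with $f=0$ and $D_s\psi=0$. By (5), in a suitable gauge $\psi=c_1\cos\theta+c_2$ with real $c_1,c_2$.

The values $|\psi|=n_\pm$ at the poles give $|c_1|\in\{n,m\}$. Since $\mathcal E(\infty)=4\pi c_1^2$, the charge $|c_1|$ does not depend on the sequence.

### B. Exclusion of charge $n$

Where $\psi\ne0$, equations (5) imply

$$\nabla\cdot\Big(\frac{\nabla\chi}{w|\psi|^2}\Big)=\frac\chi{w'} .$$

Put $g=\chi/(\varpi^2r)$. This function is smooth, even in $s$, and $O(\sin\theta)$. Near $\theta=0$ it satisfies

$$g_{ss}+3\coth s\,g_s+g_{\theta\theta}+\theta^{-1}g_\theta-n_+^2\theta^{-2}g=O(|g|+|\nabla g|),$$

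with uniform constants, and similarly near $\theta=\pi$.

For small $\theta_0$ and $0<\varsigma<\min(n_+,2)$, the function $(\theta/\theta_0)^\varsigma+(s-s_0)^2$ is a barrier on $\{\theta<\theta_0,\ |s-s_0|<1\}$. Thus

$$|g|\le C\sin^{1/2}\theta\,\sup|g|\ \text{ everywhere},\qquad g=O(\theta^{3/2})\ \text{ at }\theta=0 .\tag{B3}$$

In particular $f=O(\theta^{1/2})$ at $\theta=0$.

Suppose that infinitely many of the $A_l$ of section IV.D have charge $n$. For fixed $\varrho$ we have $\mathcal E_l(\varrho)\to4\pi n^2+O(1/\varrho)$, while $\mathcal E_l(\infty)=4\pi n^2$. The identity for $\mathcal E'$ gives, uniformly in $\varrho'\ge\varrho$,

$$|\mathcal E_l(\varrho')-4\pi n^2|+\int_\varrho^\infty\!\varrho''\!\int|B_{\rm tan}|^2d\varrho''\le C\varrho^{-1/2}+o(1).$$

So the $A_l$, rescaled along any radii $\varrho_l\to\infty$, also converge to the monopole $\psi_0$.

*Compactness of the non-abelian part.* Let $\theta_*$ be the zero of $\psi_0$. Let $\epsilon_l>0$ be $\sup|g_l|$ plus the $C^5$ norm of $g_l$ on a fixed band about $\theta=\theta_*$.

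We claim that all derivatives of $g_l/\epsilon_l$ are bounded away from the axis, uniformly in $s$. Away from $\theta_*$ this follows from the scalar equation for $g$. Near $s=0$ that equation is regular when $s$ is viewed as a radius in $\mathbb R^4$.

Near $\theta_*$ we work on a small ball in the band, lifted to $\mathbb R^2\times(0,\pi)$ if it meets the horizon. In Coulomb gauge $a=O(\epsilon_l)$ in $C^2$. Fix the constant phase so that $\partial_\theta\psi$ is real at the centre and $\psi\to\psi_0$. By (5), the one-form

$$\iota=\psi_1d\psi_2-\psi_2d\psi_1=j+|\psi|^2a$$

is $O(\epsilon_l)$ in $C^2$. Use $x=\psi_1$ in place of $\theta$, and call the remaining coordinates $y$. Then

$$\psi_2|_{x=0}=-\iota_x,\qquad \partial_y\partial_x\psi_2|_{x=0}=\partial_x\iota_y,\qquad x\,\partial_x^2\psi_2=\partial_x\iota_x .$$

Since $\partial_x\psi_2=0$ at the centre, these relations give $\psi_2=O(\epsilon_l)$.

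By (5), the pair $(\psi_2,a)$ solves a homogeneous linear elliptic system with uniformly smooth coefficients. So all its derivatives are $O(\epsilon_l)$ on a smaller ball. This proves the claim.

Choose points at which a fixed fraction of $\epsilon_l$ is attained. By (B3) they stay away from the axis. After translating in $s$ if necessary, we obtain a smooth limit $\chi\not\equiv0$ solving

$$\varpi\,\partial_s\Big(\frac{\chi_s}\varpi\Big)+\chi_{\theta\theta}+\Big(\cot\theta+\frac{2n\sin\theta}{\psi_0}\Big)\chi_\theta-\frac{\psi_0^2}{\sin^2\theta}\,\chi=0 .\tag{B4}$$

There are two cases:

- $s\ge0$, and $|\chi|\le C\varpi^2r\sin^{1/2}\theta$;
- $s\in\mathbb R$, $\varpi=e^{-s}$, and $|\chi|\le Ce^{-s}\sin^{1/2}\theta$.

*Absence of such solutions.* Equation (B4) forces $\chi_\theta=0$ at $\theta_*$. So

$$Y=\frac{\chi_\theta}{\psi_0}-\frac\chi{\sin\theta}$$

is smooth. Applying $\psi_0^{-1}(\partial_\theta-\psi_0/\sin\theta)$ to (B4) gives

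$$\varpi\,\partial_s\Big(\frac{Y_s}\varpi\Big)+Y_{\theta\theta}+\cot\theta\,Y_\theta-\Big[\frac{(\psi_0+\cos\theta)^2}{\sin^2\theta}+2n+1\Big]Y=0 .$$

The angular operator is negative. Its eigenfunctions are complete and vanish at least quadratically at the poles. Interior estimates give $Y=O(\sin^{-1/2}\theta)$, with one further inverse power for each derivative. So we may project onto the eigenfunctions without boundary terms.

Each coefficient satisfies $\varpi(y'/\varpi)'=\varkappa y$ with $\varkappa>0$. In the first case $y$ vanishes at $s=0$ and at infinity, so $y=0$ by the maximum principle. In the second case $y''+y'=\varkappa y$ and $|y|\le Ce^{-s}$ on $\mathbb R$. Since $-1$ is not a characteristic exponent, again $y=0$.

Thus $Y=0$, which means $\chi=G(s)u(\theta)$. Equation (B4) becomes

$$\varpi(G'/\varpi)'+nG=0 .$$

At infinity its exponents are $-\frac12\pm i\sqrt{n-\frac14}$. No non-zero solution is $O(e^{-s})$, so $\chi\equiv0$. This contradiction shows that $A_l$ has charge $m$ for all large $l$. ∎
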